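\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\one}{{\mathbf 1}}

\begin{document}

\title[The $p$-adic Gross--Deligne formula]{Determinants of cohomology
and \\ the $p$-adic Gross--Deligne formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fres\'an showed that the determinant of the periods of an eigenspace in
the total cohomology of a variety with an automorphism of finite order
is a product of gamma values, as predicted by Gross and Deligne. We
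prove the underlying statement about motives: for any action of a finite
group on a variety of any dimension, the determinant of each part of the
total cohomology is a tensor product of motives of Fermat curves. For
these determinants, this proves Deligne's conjecture on motives of rank
one and gives the $p$-adic Gross--Deligne formula, with no hypothesis on
the reduction of the variety. It also shows that the Hodge class
spanning the determinant of the middle cohomology of a smooth projective
variety is motivated. The proof is by degeneration and needs no product
formula for periods or local constants.
\end{abstract}
\maketitle

\section{Introduction}

Let $k\subseteq\C$ be an algebraically closed field. A {\it variety\/}
is a reduced quasi-projective $k$-scheme. For a field $E\subseteq\Qb$,
let $\M_E$ be the Tannakian category of Nori motives over $k$ with
coefficients in $E$, and put $\M=\M_{\Qb}$. The direct sums of pure
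objects of $\M_\Q$ form Andr\'e's category of motives, whose morphisms
are the motivated cycles (see \cite{An} and \cite[Section~10.2]{HM}).
An isomorphism of pure motives is thus given by an absolute Hodge cycle
and respects all realizations at once. A motive is {\it of abelian
type\/} if it lies in the Tannakian subcategory generated by the
cohomology of abelian varieties.

Let $C_d$ be the smooth projective curve with affine equation
$x^d+y^d=1$. In $\M$, the action of
$\boldsymbol{\mu}_d\times\boldsymbol{\mu}_d$ splits $H^1(C_d)$ into
motives of rank one. By a {\it Jacobi motive\/} we mean a motive
isomorphic to a tensor product of such summands (for various~$d$), of
$\Qb(-1)$, and of their duals.

Let a finite group $G$ act on a variety $X$ and let $\rho$ be a
representation of $G$ over $\Qb$. Put
$H^i_c(X)_\rho={\rm Hom}_G(\rho,H^i_c(X))$, an object of $\M$, and
define a motive of rank one by
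\begin{equation}\label{det}
\det(X,\rho)=\bigotimes_i\bigl(\det H^i_c(X)_\rho\bigr)^{\otimes(-1)^i}.
\end{equation}

Deligne conjectured that every motive of rank one over a number field
comes from an algebraic Hecke character \cite[Conjecture~8.1(iii)]{D}.
Over $\Qb$ such a motive should therefore be of abelian type. For the
motive \eqref{det} this is clear when $X$ is a curve, and for cyclic
covers of curves Schoen \cite{Sc} even constructed algebraic cycles. In
higher dimension the realizations of \eqref{det} have been computed
separately. T.~Saito \cite{Sa} treated the $\ell$-adic realization.
The complex periods were treated by Saito and Terasoma \cite{ST},
Maillot and R\"ossler \cite{MR}, and Fres\'an \cite{F}, who obtained the
formula conjectured by Gross and Deligne \cite{G}. These computations
do not produce a morphism of motives, since Hodge classes are not known
to be motivated, or even absolute Hodge. Our main result supplies one.

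\begin{theorem}\label{main}
For all $X$, $G$, and $\rho$, the motive $\det(X,\rho)$ is a Jacobi
motive.
\end{theorem}

{\bf Remark.} Suppose that $X$, the action of $G$, and $\rho$ are
defined over number fields. A motive of rank one that becomes of CM
abelian type over $\Qb$ comes from a Hecke character
\cite[Chapter~I]{Sp}. So Theorem~\ref{main} proves Deligne's conjecture
for $\det(X,\rho)$, in the category of motives for absolute Hodge cycles.

In some cases one can isolate the middle degree.

\begin{corollary}\label{middle}
Let $X$ be smooth, projective, and connected, of dimension~$n$.

{\rm (a)} One has $\det H^n(X)\cong\Q(-nb/2)$ in $\M_\Q$, where
$b=\dim H^n(X)$.

{\rm (b)} If $H^i(X)_\rho$ is of abelian type for all $i<n$, then
$\det H^n(X)_\rho$ is of abelian type.
\end{corollary}

Part (a) says that the Hodge class on $X^b$ spanning
$\bigwedge^bH^n(X,\Q)$ is motivated, hence is algebraic if the standard
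conjecture of Lefschetz type holds. The hypothesis of part~(b) is
satisfied by all surfaces, all threefolds with $h^{2,0}=0$, and all
complete intersections. For these varieties the Hodge classes obtained
from such determinants, which are the analogues in higher weight of the
Weil classes, are therefore motivated and absolute Hodge.

We now describe the $p$-adic problem. Take $k=\Qb$, let $X$ be smooth
and projective, and let $\sigma$ be an automorphism of $X$ with
$\sigma^d=1$, $d\geq2$. Put $\zeta=\exp(2\pi i/d)$. For
$u\in(\Z/d\Z)^\times$ we indicate by a subscript $u$ the subspace on
which $\sigma^*$ acts as $\zeta^u$. Choose a basis $e_u$ of the
$\Qb$-line
\[ \bigotimes_i\bigl(\det H^i_{\rm DR}(X)_u\bigr)^{\otimes(-1)^i}. \]
Write $\langle x\rangle$ for the fractional part of $x$. There are
rational numbers $\gamma(1),\dots,\gamma(d-1)$ such that for all $u$
\begin{equation}\label{hodge}
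\sum_{r,s}(-1)^{r+s}\,r\dim H^s(X,\Omega^r_X)_u=
\sum_{a=1}^{d-1}\gamma(a)\Bigl\langle\frac{au}{d}\Bigr\rangle
\end{equation}
(see \cite{G}, \cite{F}). Fres\'an's theorem says that the complex
period of $e_u$ is an algebraic multiple of
$\prod_a\Gamma(1-\langle au/d\rangle)^{\gamma(a)}$.

Fix a prime $p$, an embedding $\Qb\subseteq\Qb_p$, and an element
$\tau\in{\rm Gal}(\Qb_p/\Q_p)$ inducing the $p$-th power map on the
residue field. After the choice of a branch of the logarithm, $p$-adic
Hodge theory \cite{Ts} gives an isomorphism
\[ H^i_{\rm DR}(X)\otimes_{\Qb}\Qb_p\cong
D_{\rm pst}\bigl(H^i_{\text{\rm\'et}}(X,\Q_p)\bigr)
\otimes_{\Q_p^{\rm ur}}\Qb_p. \]
Let $\Phi$ be the $\tau$-semilinear operator on the left-hand side that
corresponds to $\varphi\otimes\tau$, where $\varphi$ is the Frobenius of
$D_{\rm pst}$. When $X$ has good reduction, this is the crystalline
Frobenius of Berthelot and Ogus \cite{BO}. If $p\nmid d$, then $\Phi$
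carries $e_u$ to a multiple of $e_{pu}$. Let $\Gamma_p$ be Morita's
$p$-adic gamma function and let $\sim$ denote equality up to a factor in
$\Qb^\times$.

\begin{theorem}\label{padic}
If $p$ is an odd prime not dividing $d$ and $\gamma$ satisfies
\eqref{hodge}, then for all $u\in(\Z/d\Z)^\times$
\[ \Phi(e_u)\sim\prod_{a=1}^{d-1}
\Gamma_p\Bigl(\Bigl\langle\frac{apu}{d}\Bigr\rangle\Bigr)^{\gamma(a)}
\;e_{pu}. \]
\end{theorem}

{\bf Remark.} Nothing is assumed about the reduction of $X$ at $p$.
Formulas of this kind were proved by Coleman \cite{C} for Fermat curves
and by Ogus \cite{O} for elliptic curves with complex multiplication;
see also \cite{Ka} and \cite{KO}. The formula is not contained in the
$\ell$-adic one, because eigenvalues of Frobenius only see the product
of the coefficients of $\Phi$ over an orbit $u,pu,p^2u,\dots$. Under
the hypothesis of Corollary~\ref{middle}(b) we prove the formula for
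$H^n$ alone as well. We do not prove it for a single degree in general;
that case is open for complex periods too.

The idea of moving a determinant in a family until a Fermat curve
appears is due to Gross \cite{G}. Our families are degenerate, and we
pass to the limit using Beilinson's description of nearby cycles
\cite{B}. The resulting formula, Proposition~\ref{special}, is an
analogue for determinants of those of A'Campo \cite{AC} and of Denef and
Loeser (see \cite{AIS}). The last step of the induction, projection to
a hypersurface, is borrowed from the proof of the degree formula of
Levine and Morel \cite{LM}.

\section{Proof of Theorem \ref{main}}

We use Nori motives over a base, with coefficients extended to $\Qb$.
We need only the following facts, due to Ivorra and Morel \cite{IM},
Terenzi \cite{Te}, and Tubach \cite{Tu}. To each variety $U$ is attached
an idempotent complete tensor triangulated category $D(U)$ with unit
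$\one$. These categories carry the six operations, with localization
triangles, proper base change, the projection formula, and purity for
smooth pairs. One has $D({\rm Spec}\,k)=D^b(\M)$, and the compactly
supported cohomology of $\one\in D(U)$ is $H^*_c(U)$. There is a
conservative Betti realization $D(U)\to D^b_c(U(\C),\Qb)$ that commutes
with the six operations. Finally, $D(U)$ has a $t$-structure for which
the realization is exact with respect to the ordinary $t$-structure on
the target.

We write $\HH^q$ for the cohomology functors of this $t$-structure and
call the objects of its heart {\it motivic sheaves}. On motivic sheaves
the realization is exact and faithful. A motivic sheaf is {\it lisse\/}
if its realization is a local system. A representation of $\pi_1(U)$
with finite image defines a lisse motivic sheaf, cut out of a sum of
copies of $\pi_*\one$ for a finite \'etale cover $\pi$. We call these
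{\it Artin sheaves}. Their formation commutes with tensor products,
pullback, and finite \'etale direct image. For a unit $f$ on $U$ and
$a\in\Q/\Z$, we denote by $f^a$ the Artin sheaf of rank one having the
monodromy of the function $f^a$.

Let $\Pi$ be the group of isomorphism classes of rank one objects of
$\M$, modulo the subgroup of Jacobi motives, written additively. For
$K\in D(U)$ put
\[ \delta(U,K)=\sum_i(-1)^i[\det H^i_c(U,K)]\in\Pi. \]
This is additive with respect to distinguished triangles and
stratifications of $U$, and it is unchanged by Tate twists. If $\chi$
denotes the compactly supported Euler characteristic, the K\"unneth
formula gives
\begin{equation}\label{kunneth}
\delta(U\times U',K\boxtimes K')=\chi(U',K')\,\delta(U,K)+
\chi(U,K)\,\delta(U',K').
\end{equation}

Let $\pi:X\to X/G$ be the quotient map. The class of $\det(X,\rho)$ in
$\Pi$ is $\delta(X/G,K)$, where $K={\rm Hom}_G(\rho,\pi_*\one)$. We
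can stratify $X/G$ by smooth connected varieties on which $K$ is an
Artin sheaf. By Brauer's induction theorem, an Artin sheaf is a virtual
sum of direct images of Artin sheaves of rank one under finite \'etale
maps. Theorem~\ref{main} is thus reduced to the following statement.

\begin{proposition}\label{rankone}
If $L$ is an Artin sheaf of rank one on a variety $U$, then
$\delta(U,L)=0$.
\end{proposition}

The proof rests on the behavior of $\delta$ under degeneration. Let
$S\subseteq\A^1$ be an open set containing $0$, with coordinate $t$. Let
$Y$ be a smooth connected variety and $\pi:Y\to S$ a surjective
projective morphism. Let $B\subseteq Y$ be a divisor with simple normal
crossings that contains $\pi^{-1}(0)$, and let $L$ be an Artin sheaf of
rank one on $V=Y\setminus B$. Denote by $D_i$, $i\in I$, the components
of $\pi^{-1}(0)$ and by $D_i^\circ$ the complement in $D_i$ of the other
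components of $B$. For $b\in\Q/\Z$ put
\[ I(b)=\{i\in I\mid\text{$L\otimes t^b$ is unramified along $D_i$}\}. \]
For $i\in I(b)$, extending $L\otimes t^b$ across $D_i^\circ$ and
restricting gives an Artin sheaf $L_{i,b}$ on $D_i^\circ$. The number
of $b$ with $i\in I(b)$ is the multiplicity $N_i$ of $D_i$ in the
divisor of~$t$. We prove the following result in Section~3.

\begin{proposition}\label{special}
For all but finitely many $s\in S(k)$, the fiber $V_s$ satisfies
\[ \delta(V_s,L)=\sum_{b\in\Q/\Z}\ \sum_{i\in I(b)}
\delta(D_i^\circ,L_{i,b}). \]
\end{proposition}

We prove Proposition~\ref{rankone} by induction on $n=\dim U$. The case
$n=0$ is trivial because $k$ is algebraically closed. Let $n\geq1$ and
assume the proposition in dimensions less than $n$. We may take $U$
irreducible, with function field $F$. By the induction hypothesis,
$\delta(U,L)$ does not change when $U$ is replaced by a dense open
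subset. It therefore depends only on $F$ and on the character of the
absolute Galois group of $F$ defined by $L$, and we denote it by
$\delta(F,L)$.

Call the pair $(F,L)$ {\it split\/} if $F=F_0(z)$ with $z$
transcendental over $F_0$ and
\[ L=L_0\otimes z^a\otimes(1-z)^{a'} \]
for some $a,a'\in\Q/\Z$ and some $L_0$ defined over $F_0$. The compactly
supported cohomology of $z^a\otimes(1-z)^{a'}$ on
$\A^1\setminus\{0,1\}$ is a direct summand of that of an open subset of
a Fermat curve. Its composition factors are therefore Jacobi motives.
By \eqref{kunneth} and the induction hypothesis,
\begin{equation}\label{split}
\text{$\delta(F,L)=0$ if $(F,L)$ is split.}
\end{equation}

\begin{lemma}\label{twist}
Let $F$ be a function field of dimension $n$ over $k$, let
$f\in F\setminus k$, and let $a\in\Q/\Z$. For every $L$ and all but
finitely many $s\in k$,
\[ \delta(F,L\otimes(f-s)^a)=\delta(F,L\otimes f^a). \]
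\end{lemma}

We first show how the lemma completes the induction. Apply it a second
time, with $f$ replaced by $1/f$ and $L$ replaced by $L\otimes f^a$.
Since $f\cdot(1/f-1/s)$ is a constant multiple of $f-s$, we get
$\delta(F,L\otimes(f-s)^a)=\delta(F,L)$ for all but finitely many $s$.
Hence $\delta(F,L\otimes f^a)=\delta(F,L)$. By Kummer theory every
character of finite order has the form $f^a$, so
\begin{equation}\label{indep}
\text{$\delta(F,L)=\delta(F,\one)$ for all $L$.}
\end{equation}
Together with \eqref{split}, this gives
\begin{equation}\label{ruled}
\text{$\delta(F,L)=0$ for all $L$ if $F$ is ruled,}
\end{equation}
where {\it ruled\/} means that $F=F_0(z)$ with $z$ transcendental over
$F_0$.

An arbitrary $F$ is the function field of a hypersurface $P=0$ in
$\A^{n+1}$, with $P$ irreducible. By Hironaka's theorem there is a
sequence of blowups with smooth centers $Y\to\PP^{n+1}$ such that $P$
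defines a morphism $Y\to\PP^1$ whose fibers over $0$ and $\infty$ are
supported on divisors with simple normal crossings. One component of the
fiber over $0$ is the strict transform of the hypersurface, and it has
multiplicity one. Every other component of these two fibers is either
exceptional or the strict transform of the hyperplane at infinity, hence
is ruled. Apply Proposition~\ref{special} with $L=\one$, first with
$t=P$ and then with $t=1/P$, taking for $B$ the reduced fiber $t=0$. By
\eqref{ruled}, a general fiber $Y_s$ satisfies both
\[ \delta(Y_s,\one)=\delta(F,\one)\quad\text{and}\quad
\delta(Y_s,\one)=0. \]
Equation \eqref{indep} now gives Proposition~\ref{rankone} in dimension
$n$.

\begin{proof}[Proof of Lemma $\ref{twist}$]
Choose a smooth projective model $X$ of $F$ on which $f$ defines a
morphism to $\PP^1$, together with a simple normal crossings divisor
$\Sigma$ such that $f$ is a unit and $L$ is an Artin sheaf on
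$X\setminus\Sigma$. The divisor of $g=f/t$ on $X\times\A^1$ is supported
on the simple normal crossings divisor
$(\Sigma\times\A^1)\cup(X\times\{0\})$. By repeatedly blowing up closed
strata of this divisor and of its reduced total transforms, we obtain
$Y\to X\times\A^1$ such that $g$ is a morphism $Y\to\PP^1$ (this is
principalization of a monomial ideal). Let $B'$ be the reduced total
transform on $Y$ and put $B=B'\cup g^{-1}(1)$. Then
\[ V=Y\setminus B=\{(x,t)\mid x\notin\Sigma,\ t\neq0,\ f(x)\neq t\}. \]

We check that $B$ has simple normal crossings along $t=0$. Let $y$ be a
point with $t(y)=0$ and $g(y)=1$, lying over $x\in X$. Since $f=gt$ we
have $f(x)=0$. So there are analytic coordinates at $x$ in which
$\Sigma$ is a union of coordinate hyperplanes and $f$ is a monomial. In
these coordinates $Y$ is a toric modification and $g$ is a nontrivial
character of the torus. As $g(y)$ is finite and nonzero, $g$ restricts
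to a nontrivial character of the orbit through $y$. Thus $g^{-1}(1)$ is
smooth at $y$ and transverse to the stratum of $B'$ through $y$. Since
$Y\to\A^1$ is proper, $B$ has simple normal crossings over an open set
$S$ containing $0$.

Apply Proposition~\ref{special} over $S$ to the sheaf
${\mathcal L}=L\otimes(f-t)^a$. The left-hand side is
$\delta(F,L\otimes(f-s)^a)$. The strict transform of $X\times\{0\}$ has
multiplicity one and contributes $\delta(F,L\otimes f^a)$. By
\eqref{split}, it remains to show that the other components contribute
only split pairs.

Let $D$ be such a component. Its image in $X\times\A^1$ is
$Z\times\{0\}$, where $Z$ is a component of the intersection of $r\geq1$
components of $\Sigma$. Let $x_1,\dots,x_r$ be equations for these at
the generic point $\eta$ of $Z$, and let $M\cong\Z^{r+1}$ be the group
of Laurent monomials in $x_1,\dots,x_r,t$. Because $D$ arises by blowing
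up strata, ${\rm ord}_D$ is a monomial valuation. It maps $M$ onto $\Z$,
and for any basis $z_1,\dots,z_r$ of the kernel $M_D$, the function
field of $D$ is the purely transcendental extension
$k(Z)(z_1,\dots,z_r)$. We have $g=vw$, where $v\in F$ is a unit at
$\eta$ and $w\in M$. The element $w$ is primitive, since $t$ occurs in
it with exponent $-1$. By purity of the branch locus we can write
\[ {\mathcal L}\otimes t^b=L_0\otimes L_1\otimes(1-g)^a, \]
where $L_0$ comes from $X$ and is unramified at $\eta$, and $L_1$ is
given by an element of $M\otimes\Q/\Z$. Suppose that this sheaf is
unramified along $D$.

If ${\rm ord}_D\,g=0$, then $w$ is a primitive element of $M_D$ and we
may take $z_1=w$. The function $1-g$ is then a unit along $D$, so $L_1$
is unramified along $D$, i.e., it comes from $M_D\otimes\Q/\Z$. The
restriction of ${\mathcal L}\otimes t^b$ to $D$ is thus split, with
$z=g|_D=vz_1$ and $F_0=k(Z)(z_2,\dots,z_r)$.

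If ${\rm ord}_D\,g>0$, then $1-g$ restricts to $1$ on $D$. If
${\rm ord}_D\,g<0$, then $(1-g)/g$ restricts to $-1$, and we absorb
$g^a=v^a\otimes w^a$ into $L_0\otimes L_1$. In both cases $L_1$ again
comes from $M_D\otimes\Q/\Z$, and the restriction is split with $z=z_1$
and $a'=0$.
\end{proof}

\section{Proof of Proposition \ref{special}}

We keep the notation of the proposition and put $S^\circ=S\setminus\{0\}$.
Let $\pi^\circ:V\to S^\circ$ be the restriction of $\pi$ and put
$W^q=\HH^q(\pi^\circ_!L)$, so that $W^q_s=H^q_c(V_s,L)$. After shrinking
$S$ we may assume that $1\notin S$ and that all $W^q$ are lisse. Each
$W^q$ is a direct summand of the compactly supported cohomology of a
family of varieties. By the monodromy theorem, its local monodromy at
every point of $\PP^1\setminus S^\circ$ is quasi-unipotent.

Let $\Lambda$ be the lisse motivic sheaf on $S^\circ$ given by the first
relative cohomology of the family of pairs $({\mathbb G}_m,\{1,t\})$. It
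is an extension of $\one(-1)$ by $\one$ with nontrivial monodromy at
$0$. Put $\Lambda_m={\rm Sym}^m\Lambda$. There are products
$\Lambda_m\otimes\Lambda_{m'}\to\Lambda_{m+m'}$, and $\one\to\Lambda$
makes the $\Lambda_m$ into a direct system. On a fiber near $0$, the
realization of $\varinjlim\Lambda_m$ is the polynomial ring $\Qb[\ell]$,
with monodromy $\ell\mapsto\ell+1$. We take direct limits of motives in
the category of all algebraic representations of the motivic Galois
group. There they are exact, and an object lies in $\M$ exactly when its
realization has finite dimension.

Let $j:S^\circ\to S$ and $\iota:\{0\}\to S$ be the inclusions. For a
lisse motivic sheaf $W$ on $S^\circ$ put
\[ \psi(W)=\varinjlim_m\HH^0\bigl(\iota^*j_*(W\otimes\Lambda_m)\bigr). \]
Let $T$ be an automorphism of a finite-dimensional vector space $H$, and
let it act on $H\otimes\Qb[\ell]$ diagonally. Then $T-1$ is surjective
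on $H\otimes\Qb[\ell]$, and setting $\ell=0$ maps its kernel
isomorphically onto the generalized $1$-eigenspace of $T$ in $H$. It
follows that
\begin{equation}\label{vanish}
\varinjlim_m\HH^q\bigl(\iota^*j_*(W\otimes\Lambda_m)\bigr)=0
\quad\text{for $q\neq0$}
\end{equation}
and that the realization of $\psi(W)$ is the generalized $1$-eigenspace
of monodromy in a fiber of $W$ near $0$. The products on the $\Lambda_m$
give morphisms
\begin{equation}\label{product}
\psi(W)\otimes\psi(W')\to\psi(W\otimes W'),
\end{equation}
which realize to the natural inclusions of generalized eigenspaces.

Proposition~\ref{special} follows from the next two lemmas: apply the
first to each $W^q$, take the alternating sum, and apply the second for
each $b$.

\begin{lemma}\label{limit}
Let $W$ be a lisse motivic sheaf on $S^\circ$ with quasi-unipotent local
monodromy at every point of $\PP^1\setminus S^\circ$. For all
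$s\in S^\circ(k)$,
\[ \det W_s\cong\bigotimes_{b\in\Q/\Z}\det\psi(W\otimes t^b). \]
\end{lemma}

\begin{proof}
Let $r_b$ be the rank of $\psi(W\otimes t^b)$. The realizations of these
motives are the generalized eigenspaces of the monodromy of $W$ at $0$,
so $\sum_br_b$ is the rank of $W$. Put $c=\sum_br_bb$ and
$R=\det W\otimes t^c$. From \eqref{product} and the exterior product we
get a morphism
\[ \bigotimes_b\psi(W\otimes t^b)^{\otimes r_b}\to\psi(R). \]
Its realization is surjective and has the same kernel as the projection
to $\bigotimes_b\det\psi(W\otimes t^b)$. Hence
$\bigotimes_b\det\psi(W\otimes t^b)\cong\psi(R)$.

The sheaf $R$ has rank one and trivial monodromy at $0$. So
$\overline R=\HH^0(j_*R)$ is lisse on $S$ and $\psi(R)=\overline R_0$.
The group $\pi_1(S(\C))$ is generated by loops around the points of
$\PP^1\setminus S$, and each of these acts on $\overline R$ by a root of
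unity. There is therefore a connected finite \'etale cover $S'\to S$ on
which the pullback $R'$ of $\overline R$ has constant realization. Let
$\epsilon:S'\to{\rm Spec}\,k$ be the structure map. The adjunction
morphism $\epsilon^*\HH^0(\epsilon_*R')\to R'$ is an isomorphism, since
its realization is one. All fibers of $\overline R$ at $k$-points are
thus isomorphic, and $\overline R_0\cong R_s\cong\det W_s$.
\end{proof}

\begin{lemma}\label{strata}
For each $b\in\Q/\Z$,
\[ \sum_q(-1)^q[\det\psi(W^q\otimes t^b)]=
\sum_{i\in I(b)}\delta(D_i^\circ,L_{i,b}). \]
\end{lemma}

\begin{proof}
Replacing $L$ by $L\otimes t^b$, we may assume $b=0$. Let $Y_0$ be the
reduced fiber over $0$ and let
\[ V\xrightarrow{\ \alpha\ }Y\setminus Y_0\xrightarrow{\ \beta\ }Y \]
be the inclusions. We also write $\Lambda_m$ for its pullback to $V$,
and we put
\[ K_m=\beta_*\alpha_!(L\otimes\Lambda_m)|_{Y_0}. \]
By proper base change and the projection formula, the direct image of
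$K_m$ to ${\rm Spec}\,k$ is $\iota^*j_*(\pi^\circ_!L\otimes\Lambda_m)$.
So by \eqref{vanish}
\begin{equation}\label{abut}
\varinjlim_mH^q_c(Y_0,K_m)\cong\psi(W^q).
\end{equation}

Let $Z\subseteq Y_0$ be a connected stratum of $B$ and let $J$ index the
components of $B$ that contain $Z$. We compute the restriction of $K_m$
to $Z$.

Suppose first that $J\not\subseteq I(0)$. We claim that $K_m|_Z=0$.
Since $\Lambda_m$ is an iterated extension of Tate twists of $\one$, it
suffices to treat $m=0$, and we may pass to the realization. On a
polydisc around a point of $Z$, the complex $\beta_*\alpha_!L$ is an
external product with one factor for each coordinate. For a component of
$B$ not contained in $Y_0$, the factor is an extension by zero. For a
component $D_i$ with $i\notin I(0)$, it is the derived direct image of a
nontrivial local system of rank one on a punctured disc. In either case
its stalk at the origin vanishes, which proves the claim.

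Suppose now that $J\subseteq I(0)$, and remove from $Y$ the components
of $B$ not indexed by $J$. Then $\alpha$ is the identity, $L$ extends to
an Artin sheaf $\overline L$ on $Y$, and $K_m$ is the restriction of
$\overline L\otimes\beta_*\Lambda_m$. The object $\beta_*\one$ is the
tensor product of the direct images of $\one$ from the complements of
the $D_i$, $i\in J$, so purity gives
\begin{equation}\label{purity}
\HH^q(\beta_*\one)|_Z\cong\bigoplus_{J'\subseteq J,\ |J'|=q}\one(-q).
\end{equation}
The sheaves $\HH^q(\beta_*\Lambda_m)|_Z$ are lisse. The direct limit of
their stalks is the group cohomology $H^q(\Z^J,\Qb[\ell])$, where the
$i$-th generator acts by $\ell\mapsto\ell+N_i$. Let $A$ be the kernel of
the map $\Z^J\to\Z$ given by the $N_i$. Writing $\Z^J=A\oplus\Z$, we
find
\[ H^q(\Z^J,\Qb[\ell])=H^q(A,\Qb), \]
and the map to this group from the stalk $H^q(\Z^J,\Qb)$ of
\eqref{purity} is restriction to~$A$. Fix $i_0\in J$. Since
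$N_{i_0}\neq0$, the projection $A\to\Z^{J\setminus\{i_0\}}$ is injective
with finite cokernel. So the sum of the terms of \eqref{purity} with
$i_0\notin J'$ maps isomorphically onto $H^q(A,\Qb)$. We obtain
compatible morphisms of motivic sheaves
\begin{equation}\label{indiso}
\overline L|_Z(-q)^{\oplus\binom{|J|-1}{q}}\to\HH^q(K_m)|_Z.
\end{equation}
Because the realization is exact and faithful, these are injective and
each cokernel maps to zero at some later stage. Thus \eqref{indiso}
induces isomorphisms on $\varinjlim_mH^*_c(Z,-)$.

The long exact sequences given by the stratification of $Y_0$ and by the
truncations of $K_m$ are functorial in $m$. We pass to the limit, where
all their terms lie in $\M$, and take determinants. By \eqref{abut} and
\eqref{indiso}, the left-hand side of the lemma equals
\[ \sum_Z\ \sum_q(-1)^q\binom{|J|-1}{q}\,\delta(Z,\overline L), \]
the outer sum being over the strata with $J\subseteq I(0)$. The inner
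sum vanishes unless $|J|=1$, and the strata with $|J|=1$ are the
$D_i^\circ$, $i\in I(0)$.
\end{proof}

\section{Application of results of Andr\'e and Coleman}

Andr\'e proved that every Hodge class on an abelian variety is motivated
\cite[Th\'eor\`eme~0.6.2]{An}. Hence two motives of abelian type are
isomorphic if their Hodge structures are. An object of $\M_E$ is of
abelian type if and only if its extension of scalars to $\Qb$ is, since
both conditions say that the same subgroup of the motivic Galois group
acts trivially.

\begin{proof}[Proof of Corollary $\ref{middle}$]
By Poincar\'e duality, $\det H^i(X)\otimes\det H^{2n-i}(X)$ is a Tate
motive for $i<n$. Theorem~\ref{main} with $G$ trivial then shows that
$\det H^n(X)$ is of abelian type. It has the Hodge structure of
$\Q(-nb/2)$, which proves (a). For (b), cup product with a $G$-invariant
ample class gives $H^{2n-i}(X)_\rho\cong H^i(X)_\rho(i-n)$ for $i<n$.
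So all factors of \eqref{det} other than the middle one are of abelian
type, and by Theorem~\ref{main} the middle one is too.
\end{proof}

Now let $k=\Qb$ and $E=\Q(\zeta)$, and let $p$ be an odd prime not
dividing $d$. The operator $\Phi$ is compatible with pullbacks, cup
products, and Poincar\'e duality, and it multiplies the class of a cycle
of codimension $r$ by $p^r$. It therefore acts on the de Rham
realization of Andr\'e's category, tensored with $\Qb_p$, compatibly
with tensor products. An object $M\in\M_E$ of rank one is pure. Its de
Rham realization is a direct sum of $\Qb$-lines $M_u$,
$u\in(\Z/d\Z)^\times$, where $\zeta\in E$ acts on $M_u$ as $\zeta^u$.
Denote the Hodge type of $M_u$ by $(h_M(u),h_M(-u))$.

Let $M$ be the alternating product of the determinants over $E$ of the
summands of $H^i(X)\otimes E$ on which $\sigma^*$ acts as $\zeta$. Then
$e_u$ is a basis of $M_u$, the integer $h_M(u)$ is the left-hand side of
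\eqref{hodge}, and $M$ is of abelian type by Theorem~\ref{main}. So
Theorem~\ref{padic}, and likewise its version for $H^n$ in the situation
of Corollary~\ref{middle}(b), follows from the next proposition. Its
proof is the comparison with Fermat curves used in \cite{G} and
\cite{O}.

\begin{proposition}\label{abelian}
Let $M\in\M_E$ be of rank one and of abelian type, and let $e_u$ be a
basis of $M_u$. If $h_M(u)=\sum_a\gamma(a)\langle au/d\rangle$ for all
$u$, with $\gamma(a)\in\Q$, then
\[ \Phi(e_u)\sim\prod_{a=1}^{d-1}
\Gamma_p(\langle apu/d\rangle)^{\gamma(a)}\,e_{pu}. \]
\end{proposition}

\begin{proof}
Regard $\gamma$ as the formal sum $\sum_a\gamma(a)[a]$ of nonzero
residues modulo $d$. Call a pair $(M,\gamma)$ {\it good\/} if it
satisfies both the hypothesis and the conclusion. Good pairs form a
group under tensor product and addition. Since
$\Gamma_p(x)\Gamma_p(1-x)=\pm1$, the pair $(E(-1),[a]+[-a])$ is good.

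For $r,s\in d^{-1}\Z$ with $0<r,s<1$ and $r+s\neq1$, the form
$\omega_{r,s}=x^{dr-1}y^{ds-d}\,dx$ spans an eigenspace of
$H^1_{\rm DR}(C_d)$. It has type $(1,0)$ if $r+s<1$ and type $(0,1)$
otherwise. Coleman's formula (\cite{C}, see also \cite{Ka}) gives
\begin{equation}\label{coleman}
\Phi(\omega_{r,s})\sim
\frac{\Gamma_p(\langle pr+ps\rangle)}
{\Gamma_p(\langle pr\rangle)\,\Gamma_p(\langle ps\rangle)}\,
\omega_{\langle pr\rangle,\langle ps\rangle}.
\end{equation}
Let $a,b,c$ be nonzero residues with $a+b+c=0$. Let $J_{a,b,c}$ be the
summand of $H^1(C_d)\otimes E$ on which
$(\zeta_1,\zeta_2)\in\boldsymbol{\mu}_d\times\boldsymbol{\mu}_d$ acts by
pullback as $\zeta_1^{-a}\zeta_2^{-b}$. Its $u$-th line is spanned by
$\omega_{\langle-au/d\rangle,\langle-bu/d\rangle}$, so
\[ h_{J_{a,b,c}}(u)=\langle au/d\rangle+\langle bu/d\rangle+
\langle cu/d\rangle-1. \]
By \eqref{coleman}, the pair $(J_{a,b,c}(-1),[a]+[b]+[c])$ is good.

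The elements $[a]+[-a]$ and $[a]+[b]+[c]$ generate the group of integral
formal sums $\sum_an_a[a]$ with $\sum_an_aa\equiv0\pmod d$. Choose
$N\geq1$ such that $N\gamma$ lies in this group. Then there is a good
pair $(J,N\gamma)$. The motives $J$ and $M^{\otimes N}$ have rank one
over $E$ and the same Hodge types, so their Hodge structures are
$E$-linearly isomorphic. Both are of abelian type, hence
\begin{equation}\label{final}
M^{\otimes N}\cong J.
\end{equation}
Thus $(M^{\otimes N},N\gamma)$ is good, and extracting $N$-th roots
shows that $(M,\gamma)$ is good.
\end{proof}

The isomorphism \eqref{final} does not involve $p$. At the primes
excluded from Theorem~\ref{padic} it still reduces the computation of
$\Phi(e_u)$ to the case of the Fermat curve $C_d$, which for odd $p$
dividing $d$ is also treated in \cite{C}. Applied to the comparison of
Betti and de Rham cohomology, together with Euler's beta integral, it
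gives a new proof of Fres\'an's theorem.

\end{document}
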